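\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\DontPrintSemicolon
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\bar a}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}

\title{Column-Sparse Packing Integer Programs: Beating the Integrality Gap and the Threshold for Unit Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study packing integer programs in which every variable appears in at most $k$ constraints. The best known approximation ratio for these programs is $2k + o(k)$, even with unit weights, and it matches the integrality gap of the linear program behind it. The best known hardness is $k/4 - o(k)$. We settle the unit weight case: the optimal ratio is $(1/2 + o(1))k$ unless $\mathsf{NP} \subseteq \mathsf{BPP}$. Both the algorithm and the hardness are new. For arbitrary weights, and more generally for monotone submodular objectives, we improve the ratio to $(17/16 + o(1))k$. The same bounds hold for independent sets in $k$-interval graphs.

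Our algorithm is a deterministic hybrid of greedy and local search. It builds on the auxiliary weights of Feldman and Ward~\cite{FW}, which we turn from a tool of the analysis into choices made by a linear program, and on a quadratic potential of Hajiaghayi and Mittal~\cite{HM}.

\medskip
\noindent\textbf{keywords:} packing integer program, column sparsity, submodular function, local search, hardness of approximation
\end{abstract}

\section{Introduction}\label{sec:intro}

A packing integer program asks for a most valuable set of items that obeys a list of knapsack constraints. The general problem contains maximum independent set, so one has to restrict the constraint matrix to get a good approximation. A well-studied restriction is \emph{$k$-column sparsity}, which says that each item appears in at most $k$ constraints. We refer to the resulting problem as $k$-CS-PIP. If all sizes are $0$ or $1$ and all capacities are $1$, it becomes $k$-set packing.

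The first ratios for $k$-CS-PIP that depend only on $k$ were $O(2^k k^2)$ and then $O(k^2)$; see Pritchard and Chakrabarty~\cite{PC}. Bansal, Korula, Nagarajan and Srinivasan~\cite{BKNS} obtained $\mathrm{e}k + o(k)$ by rounding a strengthened linear program, and they showed that this program has an integrality gap of at least $2k - 1$. Brubach, Sankararaman, Srinivasan and Xu~\cite{BSSX} then reached $2k + o(k)$, which exhausts the relaxation. Both papers also give $O(k)$ ratios, with larger constants, for monotone submodular objectives. To our knowledge, it has remained open whether any algorithm beats the leading constant $2$, even for unit weights.

Meanwhile, $k$-set packing and its matroid generalizations have seen rapid progress. Singer and Thiery~\cite{ST25} combined greedy with local search to improve on greedy for weighted matroid $k$-intersection, and Feldman and Ward~\cite{FW} extended this approach to submodular objectives. After further improvements~\cite{ST26,TZ}, Hajiaghayi and Mittal~\cite{HM} proved that the optimal ratio for $k$-set packing is $(1/4 + o(1))k$. Their hardness result applies to $k$-CS-PIP as well.

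These algorithms do not apply to $k$-CS-PIP. They rely on the fact that one selected item can be blamed for blocking at most $k$ items of an optimal solution. In a packing program, an item that fills a single constraint may block any number of small items. Table~\ref{tab:results} shows the resulting gap and our bounds.

\begin{table}[h]
\centering
\begin{tabular}{l|cc|cc}
 & \multicolumn{2}{c|}{Approximation} & \multicolumn{2}{c}{Hardness}\\
Objective & previous & new & previous & new\\ \hline
Cardinality & $2k$ \cite{BSSX} & $k/2$ & $k/4$ \cite{HM} & $k/2$\\
Linear & $2k$ \cite{BSSX} & $17k/16$ & $k/4$ \cite{HM} & $k/2$\\
Monotone submodular & more than $2k$ \cite{BKNS,BSSX} & $17k/16$ & $k/4$ \cite{HM} & $k/2$
\end{tabular}
\caption{Bounds for $k$-CS-PIP, up to $o(k)$ terms.}\label{tab:results}
\end{table}

\subsection{Our Results}

We first recall the idea of Feldman and Ward. A greedy algorithm for a submodular function $f$ uses marginal values as weights, and these depend on the algorithm's own earlier choices. Feldman and Ward give every element of an optimal solution $O$ a static \emph{auxiliary weight}, namely its marginal value within $O$. They show that the total amount by which the actual marginals fall short of the auxiliary weights is at most the value of the algorithm's solution. Hence, either the static weights are accurate or the solution is already good.

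In~\cite{FW}, the auxiliary weights are unknown to the algorithm. We need the algorithm to know them, because it has to charge each item in advance for the unboundedly many items it may block. We therefore let a linear program choose a static weight for every item, and we use the discrepancy bound of~\cite{FW} as a cutting plane. The algorithm discards any group of items that fails to deliver its promised weight, whether because marginals have dropped or because few of its items fit together. If too much is discarded, the discrepancy bound separates the fractional solution from $O$. This single inequality handles submodularity and also cuts off the integrality gap examples. We do not need the random shift of~\cite{FW,ST25}.

The items that remain are selected in small batches, heaviest first. The selection is guided by a quadratic potential, and a cheap batch is found by moving through a sequence of local packings. This scheme is due to Hajiaghayi and Mittal~\cite{HM}. We give a self-contained variant that weighs a conflict by the geometric mean of the two weights, where they use the arithmetic mean. Two further ingredients deal with what is special to packing programs. A spectral peeling lemma orders the items so that unbalanced conflicts can be paid for in the style of fractional local ratio~\cite{BHNSS}. A pessimistic estimator keeps small items from overflowing a constraint.

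\begin{theorem}\label{thm:alg}
For every $\eps > 0$ there is a $k_0$ and a deterministic polynomial time algorithm that, for all $k \geq k_0$, approximates $k$-CS-PIP within $(17/16 + \eps)k$ for non-negative monotone submodular objectives, and within $(1/2 + \eps)k$ for the cardinality objective. The degree of the polynomial depends only on $\eps$.
\end{theorem}

The ratio for the cardinality objective is twice that of $k$-set packing. We show that this loss is unavoidable. In a set packing instance, both items of a conflicting pair spend a constraint on the conflict. Our reduction arranges that, essentially, only one of them does.

\begin{theorem}\label{thm:hard}
For every $\eps > 0$ and every sufficiently large fixed $k$, no randomized polynomial time algorithm approximates $k$-CS-PIP with the cardinality objective within $(1/2 - \eps)k$, unless $\mathsf{NP} \subseteq \mathsf{BPP}$.
\end{theorem}

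The two theorems determine the leading constant for unit weights. For general weights they place it between $1/2$ and $17/16$, and we do not close this remaining gap.

\subsection{Additional Related Work}

Parekh~\cite{Parekh} gave a $2k$-approximation for hypergraph demand matching, the special case in which an item has the same demand in all of its constraints. Bar-Yehuda, Halld\'orsson, Naor, Shachnai and Shapira~\cite{BHNSS} gave a $2k$-approximation for maximum weight independent set in $k$-interval graphs, where every vertex is a union of at most $k$ intervals. We know of no better general ratio for either problem, and our algorithm improves on both for large $k$. Alternating between rounding and cutting planes goes back to Carr, Fleischer, Leung and Phillips~\cite{CFLP}, and is also used in~\cite{HM}.

\paragraph{Paper Structure.} Section~\ref{sec:prelim} fixes notation and introduces the auxiliary weights. Section~\ref{sec:alg} describes our rounding algorithm, and Section~\ref{sec:analysis} analyzes it and proves Theorem~\ref{thm:alg}. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}, and Section~\ref{sec:intervals} treats $k$-interval graphs. Running times are discussed in Appendix~\ref{app:time}.

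\section{Preliminaries}\label{sec:prelim}

Throughout, $\eps \leq 1/100$ and $1/\eps$ is an integer. The constants hidden in $O(\eps)$ are absolute, and $k$ is large enough in terms of $\eps$. For a vector $x$ and a set $S$, we write $x(S) = \sum_{e \in S} x_e$.

\subsection{Constraint Preliminaries}

An instance has a set $E$ of $n$ items and a set of constraints, which we call \emph{rows}. Item $e$ has size $s_{ie} \in [0,1]$ in row $i$, and this size is positive for at most $k$ rows. A set $A \subseteq E$ is \emph{feasible} if $\sum_{e \in A} s_{ie} \leq 1$ for every row $i$.

Let $L_i = \{e : s_{ie} > 1/2\}$ be the \emph{large} items of row $i$, and let $S_i = \{e : 0 < s_{ie} \leq 1/2\}$ be its \emph{small} items. We call $e$ and $e'$ \emph{neighbors}, and write $e \sim e'$, if $e = e'$ or if some row contains both of them and at least one of them is large in it. A feasible set may contain distinct neighbors.

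Given item weights $w$ and a target $X > 0$, we use the relaxation of~\cite{BKNS}:
\[
\cP(X) = \Big\{x \in [0,1]^E \;:\; \sum_e w_e x_e = X, \ \text{ and } \sum_e s_{ie} x_e \leq 1,\ x(L_i) \leq 1 \text{ for all } i \Big\}.
\]

\begin{observation}\label{obs:sparse}
For every $x \in \cP(X)$ and $U \subseteq E$, the sum of $x_e x_{e'}$ over all unordered pairs of distinct neighbors in $U$ is at most $k \cdot x(U)$.
\end{observation}
\begin{proof}
Each pair can be labeled so that $e'$ is large in a row containing $e$. For a fixed $e$, such items $e'$ lie in at most $k$ sets $L_i$, and so have total $x$-value at most $k$.
\end{proof}

\subsection{Objective Function Preliminaries}

The objective $f$ is non-negative, monotone and submodular, and is given by a value oracle. We write $f(T \mid S) = f(S \cup T) - f(S)$, and we denote the optimum by $\OPT$. Subtracting a constant lets us assume $f(\emptyset) = 0$. The next lemma builds the auxiliary weights of~\cite{FW} into the instance.

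\begin{lemma}\label{lem:aux}
In polynomial time one can construct a $k$-column-sparse instance with positive item weights $w$ and a monotone submodular function $g$, computable in polynomial time, such that:
\begin{enumerate}
\item $0 \leq g(S) \leq w(S)$ for every set $S$;
\item some feasible set $O$ has $g(O) = w(O) \geq (1 - 3\eps)\OPT$;
\item every feasible set $S$ yields a feasible set of the original instance of value at least $g(S)$.
\end{enumerate}
For the cardinality objective, all weights are $1$.
\end{lemma}
\begin{proof}
If $f$ is linear, delete the items of weight zero and take $g = w = f$. Otherwise, let $W = \max_e f(\{e\}) \leq \OPT$; we may assume $W > 0$. Replace each item by copies with the same sizes, one of weight $\omega$ for each $\omega = W(1+\eps)^{-j} \geq \eps W/n$ with $j \geq 0$ an integer. Evaluate $f$ on a set of copies by passing to the underlying items, which keeps it monotone and submodular. Define
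\[
g(S) = \min_{S' \subseteq S} \big\{ f(S') + w(S \setminus S') \big\}.
\]
This is computable by submodular minimization~\cite{GLS}. If $S'$ and $T'$ attain the minimum for $S$ and $T$, then using $S' \cup T'$ for $S \cup T$ and $S' \cap T'$ for $S \cap T$ shows that $g$ is submodular. When $S \subseteq T$, using $T' \cap S$ for $S$ shows that $g$ is monotone. Claims 1 and 3 follow by taking $S' = \emptyset$ and $S' = S$.

For claim 2, order an optimal solution, and let $u(o) \leq W$ be the marginal value of its item $o$ with respect to the earlier ones. Put into $O$ the heaviest copy of $o$ of weight at most $u(o)$, if there is one. The items with no such copy have total $u$-value at most $2\eps W$, so $w(O) \geq (1 - 2\eps)\OPT/(1+\eps)$. By submodularity, $f(S') \geq w(S')$ for all $S' \subseteq O$. Hence, $g(O) = w(O)$.
\end{proof}

From now on, $E$, $n$, $w$, $g$ and $O$ refer to the instance of Lemma~\ref{lem:aux}.

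\section{Main Algorithm}\label{sec:alg}

The algorithm of this section receives a point $x \in \cP(X)$. It returns either a good feasible set or an inequality that separates $x$ from the indicator vector of $O$. We first describe two objects that it prepares from $x$.

\subsection{Partitioning the Items into Blocks}

The algorithm handles the items block by block. An item pays a toll for its neighbors in later blocks, and only the rest of its weight is used inside its own block. Let $\Lambda_0 = 17k/16 + 1/4$.

\begin{lemma}\label{lem:peel}
For every non-empty subset $U$ of the support of $x$, one can find a non-empty $T \subseteq U$ such that, with $c_e = x(\{e' \in U \setminus T : e' \sim e\})$, every $u \in \mathbb{R}^T$ obeys
\begin{equation}\label{eq:spectral}
\sum_{e \in T} x_e c_e u_e^2 + \frac14 \sum_{e, e' \in T,\ e \sim e'} x_e x_{e'} u_e u_{e'} \leq \Lambda_0 \sum_{e \in T} x_e u_e^2 .
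\end{equation}
Here and below, such double sums range over ordered pairs.
\end{lemma}
\begin{proof}
Start with $T = U$, and give each item a counter equal to $0$. While $T$ is non-empty and some $u$ violates~\eqref{eq:spectral}, perform the following round. Replace $u$ by its entrywise absolute value, which preserves the violation. Add $u_e^2$ to the counter of each $e \in T$, after scaling $u$ so that the largest counter in $T$ becomes exactly $1$. Then remove from $T$ all items whose counter is $1$. There are at most $|U|$ rounds.

Suppose that $T$ becomes empty, and add up the violated inequalities of all rounds. The right sides sum to $\Lambda_0 x(U)$. On the left, the terms with $e = e'$ sum to $\frac14 \sum_e x_e^2 \leq x(U)/4$.

Consider now distinct neighbors $e, e'$, where $e$ is removed no later than $e'$. Let $y$ be the counter of $e'$ at the end of the round that removes $e$. Up to and including that round, the pair contributes $\frac12 x_e x_{e'} \sum u_e u_{e'}$, which is at most $\frac12 x_e x_{e'} \sqrt y$ by Cauchy--Schwarz. Afterwards it contributes $x_e x_{e'} (1 - y)$ through $c_{e'}$. We have $\sqrt y/2 + 1 - y \leq 17/16$ for all $y \geq 0$. By Observation~\ref{obs:sparse}, the left sides thus sum to at most $\Lambda_0 x(U)$, which is a contradiction.
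\end{proof}

\begin{definition}
A \emph{plan of ratio $\Lambda$} consists of disjoint blocks $T_1, \dotsc, T_m \subseteq E$ and, for each item $e$ in a block, a rate $\mu_e > 0$ and an integer power $a_e$ of $1 + \eps$. The \emph{reduced weight} of $e$ is $v_e = a_e^2$. Its \emph{toll} $t_e$ is the sum of $\mu_{e'} v_{e'}$ over the neighbors $e'$ of $e$ in later blocks. We require:
\begin{enumerate}
\item[(P1)] $\sum_{e, e' \in S,\ e \sim e'} \mu_e \mu_{e'} a_e a_{e'} \leq 4 \sum_{e \in S} \mu_e v_e$ for every subset $S$ of a block;
\item[(P2)] $x_e/(2k) \leq \mu_e \leq x_e/(\eps k)$ and $x_e v_e \geq \eps X/(2n)$;
\item[(P3)] $v_e + t_e \leq w_e$;
\item[(P4)] $\sum_e \mu_e v_e \geq (1 - 3\eps) X/\Lambda$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:plan}
One can find a plan of ratio $\Lambda = \Lambda_0 + \eps k$. If all weights are $1$, one can find a plan of ratio $\Lambda = (2k+1)/4$.
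\end{lemma}
\begin{proof}
For unit weights, use the single block $\{e : x_e \geq \eps X/n\}$, with $a_e = 1$ and $\mu_e = 4x_e/(2k+1)$. Observation~\ref{obs:sparse} gives $\sum_{e, e' \in S,\, e \sim e'} x_e x_{e'} \leq (2k+1) x(S)$, which is (P1). The other properties are immediate.

In general, apply Lemma~\ref{lem:peel} to the support of $x$, make the resulting set the last block, and repeat on the remaining items. Then $c_e$ is the $x$-value of the neighbors of $e$ in earlier blocks. Applying~\eqref{eq:spectral} to a unit vector shows $c_e \leq \Lambda_0$. Set $\mu_e = x_e/(\Lambda - c_e)$.

We define the reduced weights from the last block to the first, so $t_e$ is known when $e$ is reached. If $x_e(w_e - t_e) < \eps X/n$, set $v_e = 0$; these items are dropped from their blocks at the end. Otherwise, let $a_e$ be the largest power of $1 + \eps$ with $a_e^2 \leq w_e - t_e$. Properties (P2) and (P3) follow.

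For (P1), apply~\eqref{eq:spectral} with $u_e = a_e/(\Lambda - c_e)$ on $S$ and $u_e = 0$ elsewhere. This bounds one quarter of the left side of (P1) by $\sum_{e \in S} x_e u_e^2 (\Lambda_0 - c_e) \leq \sum_{e \in S} \mu_e v_e$.

For (P4), we sum over the whole support of $x$. Since $\sum_e x_e t_e = \sum_e \mu_e v_e c_e$ and $x_e + \mu_e c_e = \Lambda \mu_e$,
\[
(1 - \eps) X \leq \sum_e x_e \big((1+\eps)^2 v_e + t_e\big) \leq (1+\eps)^2 \sum_e v_e (x_e + \mu_e c_e) = (1+\eps)^2 \Lambda \sum_e \mu_e v_e . \qedhere
\]
\end{proof}

\subsection{Defining the Risk of Overflow}

The neighbor relation ignores overflows caused by small items alone. We control these with an estimator. Let $p = 1/\lceil k^{3/4} \rceil$, $h_{ie} = 2 s_{ie}/p$ and $\pi_i = \sum_{e \in S_i} w_e x_e$. For $A \subseteq E$, define
\[
P_i(A) = \prod_{e \in A \cap S_i} (1 + h_{ie}), \qquad
G_i(A) = p\, \pi_i P_i(A) + \sum_{e \in A \cap S_i} w_e P_i(A \setminus \{e\}).
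\]
The \emph{risk} of $A$, and the marginal risk of an item $e$, are
\[
\Gamma(A) = 3p^2 \sum_i G_i(A), \qquad
\Delta_e(A) = 3p^2 \sum_{i :\, e \in S_i} \big( h_{ie} G_i(A) + w_e P_i(A) \big).
\]
Both are non-decreasing in $A$, and $\Gamma(A \cup \{e\}) - \Gamma(A) = \Delta_e(A)$ for $e \notin A$.

\begin{definition}
Let $A$ be the current solution. An item $e \notin A$ is \emph{risky} if $\Delta_e(A) > \eps w_e$, and \emph{stale} if $g(\{e\} \mid A) < (1 - \eps) w_e$. A set $Q \subseteq E \setminus A$ is \emph{admissible} if it is feasible by itself and
\[
g(Q \mid A) \geq (1 - \eps) w(Q), \qquad \Gamma(A \cup Q) - \Gamma(A) \leq 8\eps\, w(Q).
\]
\end{definition}
A single item that is neither risky nor stale is admissible.

\subsection{Rounding a Block}

While it works on a block, the algorithm keeps a \emph{pool} $H$ of available items and a vector $z \geq 0$ on $H$. Let $b_e = \mu_e/\eps$, and note that $b_e \leq x_e/(\eps^2 k)$ by (P2). The potential is
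\[
\Phi = 2 \sum_{e \in H} a_e z_e - \sum_{e, e' \in H,\ e \sim e'} z_e z_{e'} - \sum_{e \in H} \frac{z_e^2}{b_e}.
\]
For $N \subseteq H$ and $e \in N$, the \emph{load of $e$ inside $N$} is
\[
d_N(e) = z(\{e' \in N : e' \sim e\}) + z_e/b_e .
\]
Thus, $\partial \Phi/\partial z_e = 2(a_e - d_H(e))$.

To \emph{balance} the pool, we repeat the following while some $e \in H$ has $|d_H(e) - a_e| > \eps a_e$. We set $z_e$ to the non-negative value that maximizes $\Phi$, and remove $e$ from $H$ if this value is $0$. Balancing never decreases $\Phi$. The new value is at most $a_e b_e$, and so is the initial value $\mu_e a_e/4$ used below. Hence, $z_e \leq a_e b_e$ at all times.

Let $q_\ell = \eps^{-\ell}$, let $\ell^*$ be the least integer with $(1+\eps)^{\ell^* - 1} > 4$, and let $\bar q = q_{\ell^*}/p$. The full procedure appears as Algorithm~\ref{alg:round}.

\begin{algorithm}[h]
Compute a plan by Lemma~\ref{lem:plan}, and let $A \gets \emptyset$.\;
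\For{$j = 1$ \KwTo $m$}{
  Let $H$ be the items of $T_j$ with no neighbor in $A$, and let $z_e \gets \mu_e a_e/4$ for $e \in H$.\;
  \While{$H \neq \emptyset$}{
    Discard all risky and stale items from $H$, and then balance the pool.\;
    \lIf{$H = \emptyset$}{\textbf{break}.}
    Let $\ba \gets \max_{e \in H} a_e$, and let $Q_0$ consist of one item attaining this maximum.\;
    \For{$\ell = 0, 1, 2, \dotsc$}{
      Let $N_\ell$ be the items of $H$ with a neighbor in $Q_\ell$, and let $\theta_\ell \gets (1+\eps)^\ell \ba/4$.\;
      Let $B_\ell \gets \{e \in N_\ell : d_{N_\ell}(e) \geq \theta_\ell\}$.\;
      \lIf{$z(B_\ell) \leq \eps \ba$}{add $Q_\ell$ to $A$, remove $N_\ell$ from $H$, and \textbf{break}.}
      \lIf{$B_\ell$ has no admissible subset of size $q_{\ell+1}$}{discard $B_\ell$ from $H$ and \textbf{break}.}
      Let $Q_{\ell+1}$ be an admissible subset of $B_\ell$ of size $q_{\ell+1}$.\;
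    }
  }
}
\lIf{$y = x$ violates Inequality~\eqref{eq:cut}}{\Return this inequality.}
\Return the repaired set $A \setminus R$.\;
\caption{\textsc{Round or Cut} $(x)$}\label{alg:round}
\end{algorithm}

In a balanced pool all loads are at most $(1+\eps)\ba$. Therefore, $B_{\ell^*}$ would be empty, and the innermost loop stops with $\ell \leq \ell^*$. We call the sets added to $A$ \emph{batches}; every batch is admissible when it is added. We call a discarded set $B_\ell$ \emph{stuck}. For a stuck set $B$, let $\ba_B$ be the value of $\ba$ when it was discarded.

Let $D_1$ be the set of items discarded as risky. Let $D_2$ be the set of all other discarded items, each of which was stale or belonged to a stuck set. The inequality tested at the end, in the variables $y$, is
\begin{equation}\label{eq:cut}
\sum_{e \in D_2} v_e y_e \leq \bar q \sum_{B \text{ stuck}} \ba_B^2 + \frac{w(A)}{\eps}.
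\end{equation}

The repair uses the sorting rule of~\cite{BKNS}. In each row $i$, order $A \cap S_i$ by non-increasing size. An item belongs to $R$ if, in some row, it and its predecessors have total size more than $1$.

\section{Analysis of the Main Algorithm}\label{sec:analysis}

We show first that a batch costs the potential only about a quarter of its reduced weight. We then bound the losses due to the repair and to the discarded items, and finally combine these bounds. Unless stated otherwise, $A$ denotes the final set of selected items.

\subsection{Bounding the Cost of a Batch}

\begin{lemma}\label{lem:batch}
Adding a batch $Q_\ell$ and removing $N_\ell$ decreases $\Phi$ by at most $(1/4 + O(\eps))\, v(Q_\ell)$.
\end{lemma}
\begin{proof}
The pool is balanced, so $d_H(e) \leq (1+\eps) a_e \leq 2\ba$ for all $e \in H$. This has two consequences for every step $\ell'$ of the innermost loop. First, $z(N_{\ell'}) \leq 2\ba q_{\ell'}$. Second, every $e \in B_{\ell'}$ has $(1+\eps) a_e \geq \theta_{\ell'} \geq \ba/4$, and so
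\begin{equation}\label{eq:heavy}
a_e \geq \ba/5 \qquad \text{for all } e \in B_{\ell'}.
\end{equation}
In particular, $\ba^2 q_\ell \leq 25\, v(Q_\ell)$, and this also holds for $\ell = 0$.

Expanding the quadratic form, the decrease in $\Phi$ equals
\[
2 \sum_{e \in N_\ell} z_e (a_e - d_H(e)) + \sum_{e \in N_\ell} z_e d_{N_\ell}(e)
\leq 2\eps \ba\, z(N_\ell) + \theta_\ell\, z(N_\ell) + 2\ba\, z(B_\ell)
\leq \theta_\ell\, z(N_\ell) + 6\eps \ba^2 q_\ell .
\]
If $\ell = 0$, then $\theta_0 z(N_0) \leq (1+\eps)\ba^2/4$, and we are done.

Suppose that $\ell \geq 1$. Every $e \in Q_\ell$ lies in $B_{\ell-1}$, so at least $\theta_{\ell-1}$ of its load lies inside $N_{\ell-1}$. Using the inequality $\alpha - \theta \leq \alpha^2/(4\theta)$, which holds for all $\theta > 0$, we get
\[
z(N_\ell \setminus N_{\ell-1}) \leq \sum_{e \in Q_\ell} \big( (1+\eps) a_e - \theta_{\ell-1} \big) \leq \frac{(1+\eps)^2 v(Q_\ell)}{4\theta_{\ell-1}} .
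\]
Since $B_{\ell-1}$ is non-empty, $\theta_\ell \leq (1+\eps)^2 \ba \leq 2\ba$. Also, $z(N_{\ell-1}) \leq 2\ba q_{\ell-1} = 2\eps \ba q_\ell$. Thus,
\[
\theta_\ell\, z(N_\ell) \leq (1+\eps)^3 v(Q_\ell)/4 + 4\eps \ba^2 q_\ell .
\]
The lemma follows from $\ba^2 q_\ell \leq 25\, v(Q_\ell)$.
\end{proof}

\subsection{Repairing the Solution}

\begin{observation}\label{obs:totals}
We have $g(A) \geq (1 - \eps) w(A)$ and $\Gamma(A) \leq \eps X/k + 8\eps\, w(A)$.
\end{observation}
\begin{proof}
Sum the conditions of admissibility over the batches. For the risk, note that $\Gamma(\emptyset) = 3p^3 \sum_i \pi_i \leq 3p^3 k X \leq 3k^{-5/4} X \leq \eps X/k$.
\end{proof}

\begin{lemma}\label{lem:repair}
The set $A \setminus R$ is feasible, and $w(R) \leq \Gamma(A)$.
\end{lemma}
\begin{proof}
Items in different batches are never neighbors. So if $A$ contains a large item of row $i$, then all items of $A$ in this row belong to one batch, which is feasible. In every other row, the items that survive the repair lie in a prefix of total size at most $1$. This proves feasibility.

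Suppose that $e$ is put into $R$ because of row $i$, and let $s = s_{ie}$. The predecessors of $e$ have sizes in $[s, 1/2]$ and total size $\sigma > 1 - s \geq 1/2$. Hence, there are at least two of them, so $\sigma \geq 2s$ and therefore $\sigma > 2/3$. Let $\alpha$ be their largest size. Then $\sigma - \alpha \geq s$ and $\sigma - \alpha > 1/2 - s$, so $\sigma - \alpha > 1/4$. The products of the sizes, over all unordered pairs of predecessors, sum to at least $(\sigma^2 - \alpha\sigma)/2 > 1/12$. Consequently, $P_i(A \setminus \{e\}) \geq (2/p)^2/12 = 1/(3p^2)$, and the term of $e$ in row $i$ contributes at least $w_e$ to $\Gamma(A)$.
\end{proof}

\begin{lemma}\label{lem:risky}
We have $\sum_{e \in D_1} w_e x_e \leq 3\Gamma(A)/(\eps p)$.
\end{lemma}
\begin{proof}
By monotonicity, each $e \in D_1$ has $\Delta_e(A) > \eps w_e$. Since $\sum_e h_{ie} x_e \leq 2/p$,
\[
\sum_e x_e \Delta_e(A) \leq 3p^2 \sum_i \Big( \frac{2}{p} G_i(A) + \pi_i P_i(A) \Big) \leq \frac{3}{p} \Gamma(A). \qedhere
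\]
\end{proof}

\subsection{Turning the Discrepancy into a Cutting Plane}

Order $O$ as $o_1, o_2, \dotsc$, and let $\bar w(o_j) = g(\{o_j\} \mid A \cup \{o_1, \dotsc, o_{j-1}\})$. Call $o \in O$ \emph{intact} if $\bar w(o) \geq (1-\eps) w_o$, and \emph{damaged} otherwise. The following is the discrepancy bound of~\cite{FW} in our notation.

\begin{lemma}\label{lem:discrepancy}
The damaged items have total weight at most $w(A)/\eps$. Moreover, $g(Q \mid A') \geq (1-\eps) w(Q)$ for every $A' \subseteq A$ and every set $Q$ of intact items.
\end{lemma}
\begin{proof}
Every $o \in O$ has $\bar w(o) \leq g(\{o\}) \leq w_o$, and
\[
\sum_{o \in O} \big( w_o - \bar w(o) \big) = g(O) - g(O \mid A) \leq g(A) \leq w(A).
\]
A damaged item contributes more than $\eps w_o$ to this sum. For the second claim, submodularity gives $g(Q \mid A') \geq \sum_{o \in Q} \bar w(o)$.
\end{proof}

\begin{lemma}\label{lem:stuck}
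Every stuck set contains fewer than $\bar q$ intact items.
\end{lemma}
\begin{proof}
Suppose that a stuck set $B_\ell$ contains a set $Q'$ of $\bar q$ intact items. Let $A'$ be the solution at the time $B_\ell$ is discarded. Let $Q$ be a uniformly random subset of $Q'$ of size $q_{\ell+1}$, and let $\rho = q_{\ell+1}/\bar q$. As $\ell < \ell^*$, we have $\rho \leq p$. The set $Q$ is feasible because $Q \subseteq O$, and it obeys the condition on $g$ by Lemma~\ref{lem:discrepancy}. It remains to consider the risk.

For every row $i$,
\[
G_i(A' \cup Q) = P_i(Q)\, G_i(A') + P_i(A') \sum_{e \in Q \cap S_i} w_e P_i(Q \setminus \{e\}).
\]
Let $\sigma_i = \rho \sum_{e \in Q' \cap S_i} h_{ie}$. Since $Q'$ is feasible, $\sigma_i \leq 2\rho/p \leq 2$. Any $j$ given items of $Q'$ all belong to $Q$ with probability at most $\rho^j$. Expanding the products, we obtain
\[
\bE[P_i(Q)] \leq \exp(\sigma_i) \leq 1 + 8\sigma_i, \qquad
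\bE\big[\mathbf{1}[e \in Q]\, P_i(Q \setminus \{e\})\big] \leq \rho \exp(\sigma_i) \leq 8\rho .
\]
No item of $Q'$ is risky with respect to $A'$. Summing over the rows therefore gives
\[
\bE[\Gamma(A' \cup Q) - \Gamma(A')] \leq 8\rho \sum_{e \in Q'} \Delta_e(A') \leq 8\eps\rho\, w(Q') = 8\eps\, \bE[w(Q)].
\]
Some outcome $Q$ is thus admissible, which contradicts the fact that $B_\ell$ is stuck.
\end{proof}

\begin{lemma}\label{lem:cut}
The indicator vector of $O$ obeys Inequality~\eqref{eq:cut}. If $x$ obeys it as well, then $\sum_{e \in D_2} v_e x_e \leq 2w(A)/\eps$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:discrepancy}, an intact item is never stale. So every intact item of $D_2$ lies in a stuck set $B$, and by Lemma~\ref{lem:stuck} those in $B$ have total reduced weight at most $\bar q\, \ba_B^2$. The damaged items have total reduced weight at most $w(A)/\eps$, by (P3) and Lemma~\ref{lem:discrepancy}. This proves the first claim.

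A stuck set $B$ obeys $\eps \ba_B < z(B) \leq \sum_{e \in B} a_e b_e \leq \ba_B\, x(B)/(\eps^2 k)$, so $x(B) > \eps^3 k$. By~\eqref{eq:heavy},
\[
\sum_{e \in B} v_e x_e \geq \eps^3 k\, \ba_B^2/25 \geq 2\bar q\, \ba_B^2 ,
\]
where the last step holds for large $k$ because $\bar q = q_{\ell^*} \lceil k^{3/4} \rceil$. The stuck sets are disjoint subsets of $D_2$. Hence, at $y = x$, the first term on the right side of~\eqref{eq:cut} is at most half of the left side, and the second claim follows.
\end{proof}

\subsection{The Charging Scheme}

\begin{proposition}\label{prop:main}
If Algorithm~\ref{alg:round} returns a set, then this set is feasible and has $g$-value at least $(1 - O(\eps)) X/\Lambda$.
\end{proposition}
\begin{proof}
Let $H_j$ be the initial pool of block $j$. By (P1) and the choice of $b$, the initial potential of this block is at least
\[
\Big( \frac12 - \frac14 - \frac{\eps}{16} \Big) \sum_{e \in H_j} \mu_e v_e \geq \frac{1 - \eps}{4} \sum_{e \in H_j} \mu_e v_e .
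\]
The final potential is $0$. Balancing does not decrease $\Phi$, and discarding an item $e$ decreases it by at most $2a_e z_e \leq 2b_e v_e \leq 2x_e v_e/(\eps^2 k)$. Summing over the blocks and using Lemma~\ref{lem:batch},
\[
(1 - \eps) \sum_j \sum_{e \in H_j} \mu_e v_e \leq (1 + O(\eps))\, v(A) + \frac{8}{\eps^2 k} \sum_{e \in D_1 \cup D_2} x_e v_e .
\]
An item of $T_j \setminus H_j$ has a neighbor in $A$ that belongs to an earlier block. The sum of $\mu_e v_e$ over all such items is therefore at most the total toll $t(A)$. We add this to the last inequality, and apply (P3), (P4) and Lemmata~\ref{lem:risky} and~\ref{lem:cut}:
\[
(1 - 4\eps) \frac{X}{\Lambda} \leq (1 + O(\eps))\, w(A) + \frac{24}{\eps^3 k p} \Gamma(A) + \frac{16}{\eps^3 k} w(A).
\]
For large $k$, the last two coefficients are at most $1$ and $\eps$. Observation~\ref{obs:totals} and $\Lambda \leq 2k$ give $\Gamma(A) = O(\eps)(X/\Lambda + w(A))$. Hence, $w(A) \geq (1 - O(\eps)) X/\Lambda$. Finally, by Lemma~\ref{lem:repair} and Observation~\ref{obs:totals}, the set $A \setminus R$ is feasible and
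\[
g(A \setminus R) \geq g(A) - w(R) \geq (1 - \eps) w(A) - \Gamma(A) \geq (1 - O(\eps)) X/\Lambda . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $w_{\max}$ be the largest weight. Since $w_{\max} \leq \OPT$, we have $w_{\max}/2 \leq w(O) \leq n w_{\max}$. We try all targets $X = (1+\eps)^j w_{\max}/2$ in this range, with $j$ an integer, and keep the best solution found. One of the targets obeys $X \leq w(O) \leq (1+\eps) X$.

For each target we run the ellipsoid method. A query point outside $\cP(X)$ is separated by a constraint of $\cP(X)$. Any other query point is passed to Algorithm~\ref{alg:round}, and we stop as soon as it returns a set. All inequalities produced have polynomial encoding length, independently of the query point (Appendix~\ref{app:time}). So within polynomial time we either stop with a set, or learn that the produced inequalities have no common solution~\cite[Chapter~6]{GLS}.

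For the correct target the second outcome is impossible. Indeed, $X/w(O)$ times the indicator vector of $O$ lies in $\cP(X)$, and it obeys every inequality~\eqref{eq:cut} by Lemma~\ref{lem:cut}. By Proposition~\ref{prop:main} and Lemma~\ref{lem:aux}, we obtain a solution of value $(1 - O(\eps))\OPT/\Lambda$. Substituting the two values of $\Lambda$ from Lemma~\ref{lem:plan} and rescaling $\eps$ proves the theorem.
\end{proof}

\section{Hardness for the Cardinality Objective}\label{sec:hard}

A \emph{game} consists of a bipartite multigraph whose vertices are variables and whose edges are tests. Each variable takes a label from an alphabet, and each test accepts certain pairs of labels. The value of the game is the largest fraction of tests that one labeling satisfies. We use the following result.\footnote{If the tests carry weights, they can be replaced by multiplicities with an arbitrarily small additive change in the value. This change is absorbed by starting from smaller $\eps$ and $\delta$.}

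\begin{theorem}[Minzer and Zheng~\cite{MZ}]\label{thm:MZ}
For every $\eps > 0$, every sufficiently large power of two $K$, and every $\delta > 0$, it is NP-hard to distinguish games with alphabet size $K$ and value at least $1 - \delta$ from those with value at most $K^{-(1-\eps)}$.
\end{theorem}

Let $d = \lfloor k/(1 + 8\eps) \rfloor$, let $K$ be the least power of two with $K^\eps \geq 2d$, and let $\delta = \eps/20$. We first reduce the degrees of the game by sampling, as in~\cite{LM,MZ,HM}.

\begin{lemma}\label{lem:sample}
A game with $m$ tests can be turned, in randomized polynomial time, into a game of maximum degree $d$ such that each of the following holds with probability at least $9/10$.
\begin{enumerate}
\item If the original value is at least $1 - \delta$, then some labeling satisfies $(1 - 3\eps) dm$ tests.
\item If the original value is at most $K^{-(1-\eps)}$, then no labeling satisfies more than $2m/(1 - 3\eps)$ tests.
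\end{enumerate}
\end{lemma}
\begin{proof}
Replace every variable by as many copies as its degree, so that each side has $m$ copies. Draw $M = \lfloor (1-\eps) dm \rfloor$ tests independently. Each is a uniformly random original test, placed on uniformly random copies of its two variables. Then delete all tests at copies of degree more than $d$.

A given copy is an endpoint of a drawn test with probability $1/m$. By the Chernoff bound, a drawn test is deleted with probability at most $2\exp(-\eps^2 (1-\eps) d/3) \leq \eps/20$. In the first case, give all copies the label of their variable in an optimal labeling. The expected number of drawn tests that are deleted or unsatisfied is at most $\eps M/10$. Markov's inequality proves claim 1.

In the second case, fix a labeling of the copies. Choosing a random copy of each variable yields a random labeling of the original game. So each drawn test is satisfied with probability at most $K^{-(1-\eps)}$. For $t = \lceil 2m/(1 - 3\eps) \rceil$, the probability that at least $t$ tests are satisfied is at most
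\[
\binom{M}{t} K^{-(1-\eps)t} \leq (2d)^t K^{-(1-\eps)t} \leq K^{-(1 - 2\eps)t} \leq K^{-2m - 2\eps m}.
\]
A union bound over the $K^{2m}$ labelings proves claim 2.
\end{proof}

Next, we build a gadget that forces the tests at one variable to agree on its label. Each test occupies one \emph{slot} of the variable, and a \emph{choice} is a pair of a slot and a label. Hajiaghayi and Mittal~\cite{HM} use affine maps as labels to get a set packing gadget with about $d$ constraints per choice. We borrow the use of affine maps, and exploit large and small sizes to get by with about $d/2$.

\begin{lemma}\label{lem:gadget}
There is a system of rows over the choices of $d$ slots and $K$ labels, in which each occurrence of a choice is marked large or small, such that:
\begin{enumerate}
\item every choice occurs in at most $(1/2 + 4\eps) d$ rows;
\item for any two choices with different labels, some row has one of them large and the other small;
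\item if a choice is large in a row, then no other choice with the same label occurs in that row.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r = 2/\eps$, and let $q$ be a prime between $\eps d/(2r+2)$ and $\eps d/(r+1)$. For large $d$ we have $q^{r+1} \geq K$, so we can identify the labels with distinct affine functions $\varphi \colon \bF_q^r \to \bF_q$. Fix $I \subseteq \bF_q$ of size $r/\eps$, and let $\Omega = I^r$. The size $\beta = |\Omega|$ depends only on $\eps$, so $\beta \leq \eps d$. A \emph{line} is an axis-parallel line of the grid $\Omega$. There are $r\beta/|I| = \eps\beta$ lines.

Let $J = \lceil d/\beta \rceil$, and name the slots by distinct pairs $(j, \xi) \in \mathbb{Z}_J \times \Omega$. Let $\Out(j) = \{j, j+1, \dotsc, j + \lfloor J/2 \rfloor\}$. For any $j$ and $j'$, at least one of $j' \in \Out(j)$ and $j \in \Out(j')$ holds. There are two kinds of rows.
\begin{itemize}
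\item A \emph{point row} $(j, \xi, c)$, for $j \in \mathbb{Z}_J$, $\xi \in \Omega$ and $c \in \bF_q$. Its large choices are the choices $(j, \xi, \varphi)$ with $\varphi(\xi) \neq c$. Its small choices are the choices $(j', \xi', \varphi)$ with $j \in \Out(j')$ and $\varphi(\xi) = c$.
\item A \emph{line row} $(j, \lambda, \psi)$, for $j \in \mathbb{Z}_J$, a line $\lambda$, and an affine function $\psi$ on $\lambda$. Its large choices are the choices $(j, \xi, \varphi)$ with $\xi \in \lambda$, $\varphi(\xi) = \psi(\xi)$ and $\varphi|_\lambda \neq \psi$. Its small choices are the choices $(j', \xi', \varphi)$ with $j \in \Out(j')$ and $\varphi|_\lambda = \psi$.
\end{itemize}

\paragraph{Claim 1.} A choice is large in $q - 1$ point rows and in $r(q-1)$ line rows, which is at most $\eps d$ rows in total. It is small in at most $(J/2 + 1)(1 + \eps)\beta \leq (1+\eps)(d/2 + 3\eps d/2)$ rows. The sum is at most $(1/2 + 4\eps) d$.

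\paragraph{Claim 2.} Consider $(j, \xi, \varphi)$ and $(j', \xi', \varphi')$ with $\varphi \neq \varphi'$. By symmetry, assume $j \in \Out(j')$. If $\varphi(\xi) \neq \varphi'(\xi)$, then the first choice is large and the second is small in the point row $(j, \xi, \varphi'(\xi))$. Otherwise, $\varphi - \varphi'$ is a non-zero affine function that vanishes at $\xi$. It is therefore non-constant on some line $\lambda$ through $\xi$, and the line row $(j, \lambda, \varphi'|_\lambda)$ has the required property.

\paragraph{Claim 3.} By definition, no label has both a large and a small choice in the same row. The large choices of a point row all use one slot. In a line row, a label $\varphi$ with $\varphi|_\lambda \neq \psi$ agrees with $\psi$ on at most one point of $\lambda$, so it has at most one large choice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply Lemma~\ref{lem:sample} to a game from Theorem~\ref{thm:MZ}. Give each variable its own copy of the gadget, and assign its tests to distinct slots. Create an item for every test and every pair of labels that the test accepts. The item determines a choice at each of its two variables, and it occurs in the rows of these choices. Its size is $1$ where the choice is large, and $1/(2n)$ where the choice is small, where $n$ is the number of items. Each item occurs in at most $(1 + 8\eps) d \leq k$ rows.

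Given a labeling, take for every satisfied test the item that agrees with the labeling. By claim 3 of Lemma~\ref{lem:gadget}, this set is feasible. Conversely, by claim 2, the items of a feasible set agree on the label of every variable. They therefore belong to distinct tests, all satisfied by one labeling. So the optimum equals the largest number of simultaneously satisfiable tests.

By Lemma~\ref{lem:sample}, the optima in the two cases differ by a factor of at least $(1 - 3\eps)^2 d/2 = (1/2 - O(\eps)) k$. An algorithm with a better ratio would put an NP-hard problem in $\mathsf{BPP}$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Independent Sets in $k$-Interval Graphs}\label{sec:intervals}

In this section, each item is given as a union of at most $k$ closed real intervals, and a set is feasible if its items are pairwise disjoint.

\begin{corollary}
Theorems~\ref{thm:alg} and~\ref{thm:hard} hold also for independent sets in $k$-interval graphs.
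\end{corollary}
\begin{proof}
Let $e \sim e'$ mean that the items intersect. In $\cP(X)$, replace the row constraints by the requirement that, for each right endpoint, the items containing it have total $x$-value at most $1$. Of two intersecting intervals, one contains the right endpoint of the other, so Observation~\ref{obs:sparse} still holds. There are no small items, so $\Gamma$ and $\Delta_e$ vanish and $R = \emptyset$. The set $A$ is feasible because each batch is feasible and different batches contain no neighbors. The rest of Sections~\ref{sec:prelim}--\ref{sec:analysis} applies unchanged.

For hardness, represent the rows of the instance from Section~\ref{sec:hard} by disjoint segments. A large item of a row receives the whole segment, and the small items receive pairwise disjoint subintervals of it. This preserves the feasible sets.
\end{proof}

\appendix
\section{Polynomial Time Implementation of Algorithm~\ref{alg:round}}\label{app:time}

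\paragraph{The plan.} Testing~\eqref{eq:spectral} amounts to testing whether a rational symmetric matrix is positive semidefinite. Symmetric Gaussian elimination does this, and otherwise returns a rational violating vector of polynomial size. The counters in Lemma~\ref{lem:peel} involve only squared entries, so the scaling needs no square roots. Each round multiplies their common denominator by a number of polynomial length.

\paragraph{The search.} Every iteration of the while loop removes an item from the pool. It examines at most $\ell^*$ sets $B_\ell$, and searches each by brute force over at most $n^{q_{\ell^*}}$ subsets. The exponent $q_{\ell^*}$ depends only on $\eps$.

\paragraph{Balancing.} At most $n$ balancing steps remove an item. For large $k$ we have $b_e \leq x_e \leq 1$, so by (P2) every other step increases $\Phi$ by
\[
\frac{(a_e - d_H(e))^2}{1 + 1/b_e} \geq \frac{\eps^2 v_e b_e}{2} \geq \frac{\eps^2 X}{8kn}.
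\]
In each block, $\Phi$ starts non-negative and ends at $0$, and all removals together decrease it by at most $2\sum_e b_e v_e \leq 2X$. The number of steps is thus polynomial. A step sets one coordinate to an affine function of the others with fixed rational coefficients, so bit lengths remain polynomial.

\paragraph{The cuts.} By (P2) and (P3), the numbers $v_e$ and $\ba_B^2$ in~\eqref{eq:cut} are powers of $1 + \eps$ between $\eps X/(2n)$ and $w_{\max}$. Hence, the encoding length of~\eqref{eq:cut} is bounded by a polynomial in the input size that does not depend on $x$.

\end{document}
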